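\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.3cm]{geometry}
\usepackage{parskip}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\BC}{\mathbb C}
\newcommand{\BF}{\mathbb F}
\newcommand{\ot}{\otimes}
\newcommand{\ww}{\wedge}
\newcommand{\ep}{\epsilon}
\newcommand{\ur}{\underline{\mathbf R}}
\newcommand{\RS}{\mathbf R_S}
\newcommand{\uRS}{\underline{\mathbf R}_S}
\newcommand{\cK}{\mathcal K}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Id}{Id}

\begin{document}

\title[Explicit forms beyond the cactus barrier]{Beyond the cactus barrier: explicit cubics of border rank greater than $2.33n$, and forms of large rank in every odd degree}
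\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Waring rank, Border rank, Cactus barrier, Koszul flattenings}

\begin{abstract}
Every form of degree $2k+1$ in $n$ variables has cactus rank at most $2\binom{n+k-1}{k}$, and rank methods cannot prove a larger lower bound for its Waring rank. We pass this barrier with explicit cubics of border rank at least $(\frac73-\ep)n$, and with explicit forms of every odd degree $2k+1\geq 3$ of rank at least $(4-\ep)\binom{n+k-1}{k}$. The proofs use border substitution and Koszul flattenings.
\end{abstract}

\maketitle

\section{Introduction}

A random polynomial is hard to write as a sum of powers of linear forms, but it is difficult to name a polynomial that is. For this instance of the hay in a haystack problem, one knows exactly where the standard techniques must stop: at the \emph{cactus barrier}. We construct explicit forms that lie beyond it.

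Let $F\in S^d\BC^n$ be a form of degree $d$ in $n$ variables. Its \emph{(Waring) rank} $\RS(F)$ is the least $r$ for which $F=\ell_1^d+\cdots+\ell_r^d$ with the $\ell_i$ linear. Its \emph{border rank} $\uRS(F)$ is the least $r$ for which $F$ is a limit of such sums. Throughout, $d=2k+1$ is fixed, $n$ is large, and
$$
N:=\dim S^k\BC^n=\binom{n+k-1}{k}\sim \frac{n^k}{k!}.
$$

A general form has rank and border rank about $n^{2k}/d!$ \cite{AH}. On the other hand, every form lies in the span of a finite subscheme of the Veronese variety of length at most $2N$ \cite{BR}; that is, its \emph{cactus rank} is at most $2N$. Catalecticants, Young flattenings, and all other bounds given by the rank of a matrix that depends linearly on $F$ are limited by the same number $2N$ \cite{BB,Gal,EGOW,GMOW}. There are now methods that separate secant varieties from cactus varieties in particular cases \cite{GMR,DM}. To our knowledge, however, no explicit sequence of forms of a fixed odd degree was known to have border rank above $2N$.

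Slightly more was known for rank. The bound of \cite{LT} adds at most $n$ to the rank of a catalecticant, and the Kronecker powers of $x^2y$ are cubics of rank at least $3n-o(n)$ \cite{Zui}. For $d\geq 5$ we know of no explicit bound exceeding $2N$ by a constant factor. The analogous bound for tensors of order $2k+1$ in \cite{AFT} is $2n^k+n-O(\log n)$.

For tensors in $\BC^m\ot\BC^m\ot\BC^m$ without symmetry, Landsberg and Micha{\l}ek \cite{LM} obtained explicit border rank $2.02m$ by combining border substitution with Koszul flattenings, and Lovitz \cite{Lov} improved this to $3m-o(m)$. The cactus barrier for that format is $6m-4$. Those tensors are not symmetric, and when read as cubic forms they involve $3m$ variables. We show that the idea of \cite{LM}, carried out for forms, does cross the cactus barrier:

\begin{theorem}\label{cubicthm}
For every $\ep>0$ there is an explicit sequence of cubics $F_n\in S^3\BC^n$ such that, for all sufficiently large $n$,
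$$
\uRS(F_n)\geq \Bigl(\frac73-\ep\Bigr)n .
$$
\end{theorem}

The cubics have the shape $\sum_{i+j+l=0}c_{ijl}x_ix_jx_l$, with integer coefficients that are periodic in the indices; see \eqref{cubic}. For rank, we reach twice the barrier in every odd degree:

\begin{theorem}\label{oddthm}
For every $k\geq1$ and $\ep>0$ there is an explicit sequence of forms $G_n\in S^{2k+1}\BC^n$, with coefficients in $\{0,1,-1\}$, such that, for all sufficiently large $n$,
$$
\RS(G_n)\geq (4-\ep)\binom{n+k-1}{k}.
$$
\end{theorem}

These forms are given in \eqref{odd}. Theorem \ref{oddthm} says nothing about their border rank. We do not cross the barrier for border rank when $d\geq5$, and we have no result in even degree.

\section{Background}

We first recall the tool from \cite{LM} and explain why the barrier does not apply to it.

Write $\ur(T)$ for the border rank of a tensor $T\in A\ot B\ot C$. If $T$ is the symmetric tensor of a cubic $F$, then $\uRS(F)\geq\ur(T)$. Given a basis $\{a_i\}$ of $A$, write $T=\sum_i a_i\ot X_i$ and call the matrices $X_i$ the \emph{slices} of $T$. The following is border substitution for tight tensors \cite{LM17,LM}. We include the short proof.

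\begin{proposition}\label{subst}
Suppose that no slice of $T$ is zero, and that $T$ is fixed by a one-parameter subgroup of $GL(A)\times GL(B)\times GL(C)$ that scales the $a_i$ with distinct weights. Then the slices can be ordered so that, for every $q$, the tensor $T_q$ obtained by deleting the first $q$ of them satisfies
$$
\ur(T)\geq q+\ur(T_q).
$$
\end{proposition}

\begin{proof}
Write $T$ as a limit of sums of $r=\ur(T)\geq1$ rank one tensors. Each sum loses a term on restriction to a suitable hyperplane of $A^*$. A limit $A'$ of these hyperplanes satisfies $\ur(T|_{A'})\leq r-1$. The set of all hyperplanes with this property is thus nonempty. It is also closed and stable under the subgroup, so it contains a fixed point, which must be a coordinate hyperplane. The restricted tensor again satisfies the hypotheses, so we may repeat.
\end{proof}

\begin{remark}
The proof removes one point from a reduced scheme, and this step has no analogue for arbitrary finite schemes. Indeed, Koszul flattenings also bound cactus rank from below \cite{Gal}, so our proof of Theorem \ref{cubicthm} shows that Proposition \ref{subst} is false for cactus rank.
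\end{remark}

In both proofs we pass to $2p+1$ slices, where $p\geq 2$ is a large constant. We write
$$
m:=\binom{2p+1}{p}=\frac{2p+1}{p+1}\binom{2p}{p}.
$$

\section{Explicit forms}\label{explicitsect}

\begin{definition}
As in \cite{LM}, a sequence of forms of fixed degree with integer coefficients is \emph{explicit} if a deterministic algorithm prints the coefficients of the $n$-th form, in binary, in time polynomial in $n$.
\end{definition}

\subsection{The cubics}
Set
$$
H=p\,9^p,\qquad R=(2p+1)H,\qquad M=12pR .
$$
Let $K$ be the largest multiple of $H$ with $2K+1\leq n$. Number the multisets of three residues modulo $M$ by distinct integers in $[0,M^3)$. Put $c_{ijl}=2^{2^t}$, where $t$ is the number of the multiset $\{i,j,l\}$ modulo $M$, and define
\begin{equation}\label{cubic}
F_n=\sum_{\substack{-K\leq i,j,l\leq K\\ i+j+l=0}}c_{ijl}\,x_ix_jx_l .
\end{equation}
For fixed $p$ the coefficients come from a finite list, so the sequence is explicit. The support, and the use of periodic coefficients, are taken from \cite{LM}.

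Let $T=\sum c_{ijl}\,x_i\ot x_j\ot x_l$ be the symmetric tensor of $F_n$. After the third index is negated, its $i$-th slice is the weighted shift
$$
X_i e_j=c_{i,j,-i-j}\,e_{j+i}\qquad(-K\leq j\leq K),
$$
where $e_{j+i}=0$ if $|j+i|>K$. The tensor is fixed by $x_i\mapsto z^ix_i$, $z\in\BC^*$, so Proposition \ref{subst} applies.

\subsection{The forms of odd degree}\label{oddconstr}
Let $g\geq 2k$ be even, let $\nu\geq 1$, and let $\eta>0$. We use $g$ groups of variables $x_{j,z}$, with $1\leq j\leq g$ and $z\in\BF_2^\nu$.

A multiset $\Theta\subset\BF_2^{2\nu g}$ is \emph{$\eta$-biased} if every nontrivial character has average of absolute value at most $\eta$ on $\Theta$. By \cite{AGHP}, such a multiset of size $O((\nu g/\eta)^2)$ can be listed in time polynomial in $\nu g/\eta$. Fix one, and write its elements as $\theta=(t_j,u_j)_{1\leq j\leq g}$ with $t_j,u_j\in\BF_2^\nu$.

Let $\Sigma$ consist of all triples $\sigma=(\mu,\kappa,\theta)$, where $\mu$ is a perfect matching of $\{1,\dots,g\}$, $\kappa\in\BF_2^g$, and $\theta\in\Theta$. For a pair $e=\{j<j'\}$ of $\mu$, put
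$$
Q_{\sigma,e}=(-1)^{\kappa_j}\sum_{z\in\BF_2^\nu}(-1)^{u_j\cdot z}\,x_{j,z}\,x_{j',z+t_j}.
$$
With one further variable $y_\sigma$ for each $\sigma\in\Sigma$, define
\begin{equation}\label{odd}
G=\sum_{\sigma\in\Sigma}y_\sigma P_\sigma,\qquad
P_\sigma=\sum_{\{e_1,\dots,e_k\}\subset\mu}Q_{\sigma,e_1}\cdots Q_{\sigma,e_k},
\end{equation}
where the last sum is over the $k$-element sets of pairs of $\mu$. All monomials of $G$ are square-free and have coefficient $\pm1$.

For a $k$-element set $J\subset\{1,\dots,g\}$, let $B_J$ be the span of the monomials that contain one variable from each group in $J$. Set
$$
B=\bigoplus_JB_J,\qquad D=\dim B_J=2^{\nu k},\qquad N_0=\dim B=\binom gk D .
$$
Let $Y_\sigma$ be the bilinear form on $B$ whose value on two monomials is the coefficient of their product in $P_\sigma$.

\begin{lemma}\label{params}
Fix $k$, $\eta>0$, $\delta>0$ and a sufficiently large integer $g_0$. For all large $n$ one can choose $g\geq g_0$ and $\nu$ so that $G_n:=G$ has at most $n$ variables, $N_0\geq(1-\delta)N$, and the sequence $G_n$ is explicit.
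\end{lemma}

\begin{proof}
Take $\nu$ maximal with $(g_0+3)2^\nu\leq n$, and then take the largest even $g$ with $(g+1)2^\nu\leq n$. Then $g_0\leq g\leq 2g_0+6$. Hence $|\Sigma|=O(\nu^2)\leq 2^\nu$ for large $n$, there is room for the $y_\sigma$, and \eqref{odd} can be expanded in polynomial time. Since $n<(g+3)2^\nu$, we have $N_0\geq\bigl(\frac{g-k}{g+3}\bigr)^k\frac{n^k}{k!}$. This is at least $(1-\delta)N$ when $g_0$ and $n$ are large.
\end{proof}

\section{Outline of the proofs}

Here we deduce both theorems from lemmas proved in \S\ref{kossect} and \S\ref{expsect}.

\subsection{Cubics}
We do not control the order in Proposition \ref{subst}, but we may choose when to stop.

\textbf{Set up.} The \emph{window at $\alpha$} is the set of integers in $[\alpha,\alpha+H)$, where $\alpha$ is a multiple of $H$ with $-K\leq\alpha<K$. It is on the positive side if $\alpha\geq0$, and on the negative side otherwise. Call a window \emph{live} if more than $9^p$ of its slices have not been deleted. At the start all windows are live. Let $q$ be the largest number of deletions after which both sides still have a live window. The next deletion affects at most one window, so one of the two sides has exactly one live window.

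For $0\leq\alpha,\beta\leq K$ define
$$
\lambda(\alpha,\beta)=\min\bigl\{\alpha,\ \beta,\ |2K-(\alpha+\beta)|,\ |2K-2(\alpha+\beta)|\bigr\}.
$$
Lemma \ref{twoclusters} shows that if the windows at $\alpha\geq0$ and $-\beta<0$ are live, then
\begin{equation}\label{twobound}
\ur(T_q)\geq 4K-2\lambda(\alpha,\beta)-\frac{6K}{p}-24M .
\end{equation}
If few windows are live, then $q$ is large. If many are live, the next lemma supplies a pair with small $\lambda$.

\begin{lemma}\label{tradeoff}
Let $0\leq\beta\leq K$, let $\mathcal P$ be a nonempty set of multiples of $H$ in $[0,K]$, and let $\tau=\min_{\alpha\in\mathcal P}\lambda(\alpha,\beta)$. Then
$$
2\tau+|\mathcal P|H\leq\tfrac43K+2H .
$$
\end{lemma}

\begin{proof}
Put $s=\frac43K-2\tau$. If $\tau\leq K/3$, then $\mathcal P\subset[\tau,K]$ gives $(|\mathcal P|-1)H\leq K-\tau\leq s$.

Suppose $\tau>K/3$. For each $\alpha\in\mathcal P$, the definition of $\lambda$ gives
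$$
\alpha+\beta\in[2\tau,\,K-\tfrac\tau2]\ \cup\ [K+\tfrac\tau2,\,2K-\tau].
$$
At least one of these intervals is nonempty, so $\tau\leq\frac23K$ and $s\geq0$. The second interval has length $\frac34s$. Since $\tau>K/3$, the first has length at most $\frac14s$. Hence $(|\mathcal P|-2)H\leq s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cubicthm}]
Suppose that the negative side has a single live window, at $-\beta$, and let $\mathcal P$ be the set of positions of the live windows on the positive side. The other case is identical, because $\lambda$ is symmetric.

There are $2K/H$ windows, and they cover every index except $K$. So at most $(|\mathcal P|+1)H+2K/p+1$ of the $2K+1$ slices remain, and
$$
q\geq 2K-(|\mathcal P|+1)H-\frac{2K}{p}.
$$
Choose $\alpha\in\mathcal P$ minimizing $\lambda(\alpha,\beta)$, and call the minimum $\tau$. Proposition \ref{subst}, \eqref{twobound} and Lemma \ref{tradeoff} give
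\begin{align*}
\uRS(F_n)\geq q+\ur(T_q)
&\geq 6K-(2\tau+|\mathcal P|H)-H-\frac{8K}{p}-24M\\
&\geq\Bigl(\frac73-\frac4p\Bigr)2K-27M .
\end{align*}
Since $2K\geq n-2H$, it suffices to take $p>4/\ep$.
\end{proof}

\subsection{Odd degree}
Substitution removes at most $n$ terms, which is negligible when $k\geq2$. We still pass to $2p+1$ slices, but now we choose slices that \emph{vanish} on $B\times B$. A sum of powers expresses a Koszul flattening as a pairing between two subspaces of an auxiliary space. When the flattening is zero these subspaces are orthogonal, and this is the source of the extra factor of two.

\begin{proof}[Proof of Theorem \ref{oddthm}]
Choose $p$ and $0<\delta<1$ with $(1-\delta)^2\,\frac{4p+2}{p+1}\geq4-\ep$. Then choose $\eta$ small and $g_0$ large, so that Lemma \ref{params} applies and
\begin{equation}\label{small}
m\Bigl(\eta+\frac{4k^2}{g_0}\Bigr)\leq\frac{\delta^2}{2}.
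\end{equation}
Suppose, for a contradiction, that $G_n=\sum_{i=1}^r\ell_i^d$ with
\begin{equation}\label{assume}
r\leq(1-\delta)\frac{4p+2}{p+1}N_0 .
\end{equation}

Let $v_i\in V:=\BC^{g2^\nu}$ be the vector of coefficients of the $x$-variables in $\ell_i$, and let $w_{i,\sigma}$ be the coefficient of $y_\sigma$. Regard polynomials in the $x$-variables as functions on $V$. Every monomial of $G_n$ is square-free and contains exactly one $y$-variable. Comparing coefficients therefore gives
\begin{align}
\sum_i f(v_i)&=0 &&\text{for every form $f$ of degree $2k+1$ on $V$},\label{vanish}\\
d!\sum_iw_{i,\sigma}\,b(v_i)\,b'(v_i)&=Y_\sigma(b,b') &&\text{for all $b,b'\in B$ and $\sigma\in\Sigma$}.\label{moment}
\end{align}
We use only these identities, so we may discard the indices with $v_i=0$.

Let $E=\BC^{2p+1}$, and let $s$ be the dimension of the space of polynomials of degree at most $m$ on $E$. Choose a general linear map $\pi:V\to E$ and put $a_i=\pi(v_i)$. Then every $a_i$ is nonzero. Moreover, $\pi$ sends any $s$ linearly independent $v_i$ to $s$ general points of $E$, and no nonzero polynomial of degree at most $m$ vanishes at $s$ general points. Consequently:
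\begin{equation}\label{general}
\text{if $\Phi\neq0$ and $\deg\Phi\leq m$, then }\dim\operatorname{span}\{v_i\mid\Phi(a_i)=0\}<s .
\end{equation}

View $B\ot\Lambda^pE$ as a space of $\Lambda^pE$-valued functions on $V$, and let
$$
U=\{f\in B\ot\Lambda^pE\mid a_i\ww f(v_i)=0\text{ for all }i\}.
$$
By \eqref{vanish}, Lemma \ref{kernel} and \eqref{assume},
$$
\dim U\geq mN_0-\frac r2\binom{2p}{p}\geq\delta N_0m .
$$
Give $B$ the inner product in which the monomials are orthonormal. Lemma \ref{balance} yields a nonzero subspace $L\subset\Lambda^pE$, with an inner product, such that the orthogonal projection $\Pi$ of $B\ot L$ onto $U_L:=U\cap(B\ot L)$ has partial trace $\Tr_B\Pi\geq\delta N_0\Id_L$.

Apply Lemma \ref{formlemma} to $L$, obtaining a nonzero bilinear form $\psi$ on $L$ and a nonzero polynomial $\Phi$ of degree at most $m$. For $f,f'\in U_L$, \eqref{moment} gives
$$
(Y_\sigma\ot\psi)(f,f')=d!\sum_iw_{i,\sigma}\,\psi\bigl(f(v_i),f'(v_i)\bigr).
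$$
By Lemma \ref{formlemma}, the terms with $\Phi(a_i)\neq0$ vanish. By \eqref{general}, the remaining terms depend only on the restriction of $f$ to a fixed subspace of $V$ of dimension less than $s$. Thus, for every $\sigma$, the form $Y_\sigma\ot\psi$ has rank at most $ms^k$ on $U_L$. This number does not depend on $n$.

By Lemma \ref{expansion} and \eqref{small}, however, the rank is at least $\frac12\delta^2N_0$ for some $\sigma$. So \eqref{assume} is impossible for large $n$, and the theorem follows from $N_0\geq(1-\delta)N$.
\end{proof}

\section{Koszul flattenings}\label{kossect}

After recalling the definition, we prove \eqref{twobound} in \S\ref{onesect} and \S\ref{twosect}. In \S\ref{zerosect} we treat the vanishing flattenings needed for Theorem \ref{oddthm}.

\subsection{Definition}
Let $\xi_1,\dots,\xi_{2p+1}$ be a basis of $E$, and let $\xi_S$ denote the induced basis vectors of its exterior powers. The \emph{Koszul flattening} of matrices $Z_1,\dots,Z_{2p+1}$ acting on a space $W$ is
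$$
\cK:\Lambda^pE\ot W\to\Lambda^{p+1}E\ot W,\qquad \omega\ot w\mapsto\sum_l(\xi_l\ww\omega)\ot Z_lw .
$$
A rank one tensor contributes rank $\binom{2p}{p}$ to this map. Hence \cite{LO}, if the $Z_l$ are linear combinations of the slices of a tensor $T'$, then
\begin{equation}\label{kos}
\ur(T')\geq\rank(\cK)\Big/\binom{2p}{p}.
\end{equation}
We say that the column $\xi_S\ot e_j$ of $\cK$ \emph{lies over} $j$.

\subsection{Slices from one window}\label{onesect}
A live window at $\alpha$ contains surviving indices $\alpha+h_1,\dots,\alpha+h_{2p+1}$, with $0\leq h_l<H$, whose subset sums $h(S)=\sum_{l\in S}h_l$ are all distinct. Indeed, choose the $h_l$ one at a time. Each must avoid the combinations of its predecessors with coefficients in $\{0,1,-1\}$, and there are at most $9^p$ of these. Let $\cK_\alpha$ be the Koszul flattening of the slices $X_{\alpha+h_l}$.

As in \cite{Lan,LM}, the flattening of such shifts breaks into small blocks. The new point is that the symmetry of the coefficients affects few of them.

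\begin{lemma}\label{onecluster}
Let $\mathcal I$ be a family of disjoint intervals of integers such that $I$ and $I+\alpha$ lie in $[-K,K]$ for each $I\in\mathcal I$. Then the columns of $\cK_\alpha$ lying over these intervals have rank at least
$$
m\sum_{I\in\mathcal I}\Bigl(\bigl(1-\tfrac1p\bigr)|I|-2M\Bigr).
$$
\end{lemma}

\begin{proof}
Let $u$ be an integer with $[u,u+R]\subset I$ for some $I\in\mathcal I$. The $m$ columns $\xi_S\ot e_{u+h(S)}$, $|S|=p$, have all their nonzero entries in the $m$ rows $\xi_{S'}\ot e_{u+\alpha+h(S')}$, $|S'|=p+1$. Call the resulting square block $C_u$. Different values of $u$ use disjoint rows and disjoint columns.

The entry of $C_u$ at $(S',S)$ is zero unless $S'=S\cup\{l\}$, in which case it is
$$
\pm\, c_{\alpha+h_l,\ u+h(S),\ -u-\alpha-h(S')} .
$$
The three indices lie, respectively, in
$$
\alpha+[0,R],\qquad u+[0,R],\qquad -u-\alpha-[0,R].
$$
Call $u$ \emph{regular} if these intervals are pairwise disjoint modulo $M$. In that case the multiset of the three residues determines $h_l$ and $h(S)$, and hence $l$ and $S$. So the nonzero entries of $C_u$ are numbers $\pm2^{2^t}$ with distinct $t$, and the nonzero terms of $\det C_u$ are, up to sign, distinct powers of $2$.

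There is at least one nonzero term, because the inclusion graph between the $p$-subsets and the $(p+1)$-subsets of a $(2p+1)$-set is regular and bipartite, and so has a perfect matching. Therefore $C_u$ is invertible for every regular $u$.

If $u$ is not regular, then one of $u-\alpha$, $u+2\alpha$, $2u+\alpha$ lies in a prescribed set of $2R+1$ residues modulo $M$. This excludes at most $4(2R+1)\leq M/p$ residues of $u$. Thus $I$ contributes at least $|I|-R-(|I|/M+1)M/p\geq(1-\frac1p)|I|-2M$ invertible blocks.
\end{proof}

\subsection{Slices from windows on opposite sides}\label{twosect}

\begin{lemma}\label{twoclusters}
If the windows at $\alpha\geq0$ and $-\beta<0$ are live in $T_q$, then \eqref{twobound} holds.
\end{lemma}

\begin{proof}
Write $\lambda=\lambda(\alpha,\beta)$. We find a Koszul flattening of rank at least
\begin{equation}\label{goal}
m\Bigl(\bigl(1-\tfrac1p\bigr)(2K-\lambda)-12M\Bigr).
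\end{equation}
Since $2-\frac1p\leq m/\binom{2p}{p}\leq2$, the lemma then follows from \eqref{kos}.

If $\lambda=\alpha$, apply Lemma \ref{onecluster} to $\cK_\alpha$ and the interval $[-K,K-\alpha]$. If $\lambda=\beta$, use $\cK_{-\beta}$ and $[-K+\beta,K]$.

Otherwise $\lambda=|2K-t\Delta|$, where $\Delta=\alpha+\beta$ and $t\in\{1,2\}$. For $0\leq c<t$ consider the intervals of integers
$$
I_c=-K+c\Delta+[0,\beta),\qquad I_c'=-K+c\Delta+[\beta,\Delta).
$$
Adding $\alpha$ on each $I_c$ and subtracting $\beta$ on each $I_c'$ permutes $-K+[0,t\Delta)$. Remove every $j$ such that $j$ or its image exceeds $K$. At most $2\max\{t\Delta-2K,0\}$ integers are removed, so at least $2K-\lambda$ remain. Next remove the $H$ largest remaining elements of each interval, or all of them if there are fewer. This leaves two families of intervals, $\mathcal I$ coming from the $I_c$ and $\mathcal I'$ from the $I_c'$. Together they have at most four members, of total size at least $2K-\lambda-4H$.

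A slice from either window sends $e_j$ to a multiple of some $e_{j'}$ with $j'\equiv j+\alpha+h\pmod\Delta$ and $0\leq h<H$. So the residue of $j'-\alpha+K$ modulo $\Delta$ lies in $[0,\beta)$ when $j$ belongs to a member of $\mathcal I$, and in $[\beta,\Delta)$ when $j$ belongs to a member of $\mathcal I'$.

For $z\in\BC$, the matrix $\cK_\alpha+z\cK_{-\beta}$ is the Koszul flattening of linear combinations of surviving slices. We have just seen that its columns over $\mathcal I$ and its columns over $\mathcal I'$ are supported on disjoint sets of rows. For general $z$, the first set of columns has rank at least that of the same columns of $\cK_\alpha$, and the second has rank at least that of the same columns of $\cK_{-\beta}$. Two applications of Lemma \ref{onecluster} give \eqref{goal}.
\end{proof}

\subsection{Slices that vanish}\label{zerosect}

\begin{lemma}\label{kernel}
Suppose $v_1,\dots,v_r\in V$ satisfy \eqref{vanish}, and $\pi:V\to E$ is a linear map with all $a_i=\pi(v_i)$ nonzero. Then the space of $f\in B\ot\Lambda^pE$ with $a_i\ww f(v_i)=0$ for all $i$ has codimension at most $\frac r2\binom{2p}{p}$.
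\end{lemma}

\begin{proof}
This space is the kernel of the evaluation map
$$
B\ot\Lambda^pE\longrightarrow\bigoplus_{i=1}^r\Lambda^p(E/\BC a_i),\qquad f\mapsto(f(v_i))_i .
$$
The target has dimension $r\binom{2p}{p}$. It carries the nondegenerate bilinear form $\sum_ia_i\ww\omega_i\ww\omega_i'$, with values in $\Lambda^{2p+1}E\simeq\BC$. For $f,f'\in B\ot\Lambda^pE$, the function $v\mapsto\pi(v)\ww f(v)\ww f'(v)$ is a form of degree $2k+1$. By \eqref{vanish}, the image of the evaluation map is therefore isotropic, so it has at most half the dimension of the target.
\end{proof}

Two elements of $\Lambda^pE$ that are killed by the same nonzero vector have zero wedge product. We need a version of this relation that stays nontrivial on an arbitrary subspace.

\begin{lemma}\label{formlemma}
Let $L\subset\Lambda^pE$ be a nonzero subspace, and put $L_a=\{\omega\in L\mid a\ww\omega=0\}$. There are a nonzero bilinear form $\psi$ on $L$ and a nonzero polynomial $\Phi$ on $E$, of degree at most $m$, such that $\psi(L_a,L_a)=0$ whenever $\Phi(a)\neq0$.
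\end{lemma}

\begin{proof}
Let $\Phi(a)$ be a minor of the map $a\ww\cdot:L\to\Lambda^{p+1}E$ that is not identically zero and has the largest possible size. Over $\{\Phi\neq0\}$ the kernels $L_a$ form a vector bundle. Suppose $\Phi(a)\neq0$ and $\omega\in L_a$. Extend $\omega$ to a local section and differentiate the equation $a\ww\omega=0$. We find that
\begin{equation}\label{deriv}
\text{for every $e\in E$ there is $\omega_e\in L$ with }e\ww\omega=a\ww\omega_e .
\end{equation}

Let $j\geq0$ be minimal such that, for some composition $\iota$ of $j$ contractions with elements of $E^*$, the map $(\omega,\omega')\mapsto\iota(\omega)\ww\omega'$ is nonzero on $L\times L$. Such a $j$ exists, since $j=p$ has this property. Fix such an $\iota$, and let $\psi$ be a nonzero coordinate of the map.

For $e\in E$ and $\zeta\in L$, the difference $\iota(e\ww\zeta)-(-1)^je\ww\iota(\zeta)$ is a combination of $(j-1)$-fold contractions of $\zeta$, and is zero if $j=0$. The minimality of $j$ therefore gives
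$$
\iota(e\ww\zeta)\ww\omega'=(-1)^j\,e\ww\iota(\zeta)\ww\omega'\qquad(e\in E,\ \zeta,\omega'\in L).
$$
Now let $\Phi(a)\neq0$ and $\omega,\omega'\in L_a$. Applying this identity to both sides of \eqref{deriv}, we get
$$
e\ww\iota(\omega)\ww\omega'=a\ww\iota(\omega_e)\ww\omega'=0
$$
for every $e\in E$, because $a\ww\omega'=0$. The element $\iota(\omega)\ww\omega'$ has degree at most $2p<\dim E$, so it is zero.
\end{proof}

\section{Expansion estimates for the proof of Theorem \ref{oddthm}}\label{expsect}

It remains to show that the forms $Y_\sigma\ot\psi$ cannot all have small rank on a large subspace. Dimension expanders were used for tensor rank bounds in \cite{Dvir}, and passing from a subspace to its orthogonal projection is the method of \cite{LZ}. Below, $\|\cdot\|$ is the Hilbert--Schmidt norm.

\subsection{Choosing the inner product}
The next lemma is a standard argument of Kempf and Ness \cite{KN}.

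\begin{lemma}\label{balance}
Let $B$ be a Hermitian space, let $\Lambda$ be a nonzero vector space, and let $U\subset B\ot\Lambda$ satisfy $\dim U\geq c\dim\Lambda$ with $c>0$. Then there is a nonzero subspace $L\subset\Lambda$, with a Hermitian inner product, such that the orthogonal projection $\Pi$ of $B\ot L$ onto $U_L=U\cap(B\ot L)$ satisfies $\Tr_B\Pi\geq c\Id_L$.
\end{lemma}

\begin{proof}
Take a minimal nonzero $L$ with $\dim U_L\geq c\dim L$. Put $l=\dim L$ and $c'=\dim U_L/l\geq c$. Every proper nonzero subspace $L'\subset L$ then has $\dim U_{L'}<c'\dim L'$.

Let $\mathbf u$ be the Pl\"ucker vector of $U_L$. Consider a nontrivial one-parameter subgroup of $SL(L)$, with weights $w_1\geq\dots\geq w_l$ on a basis of $L$. Let $L_j$ be the span of the basis vectors of index at least $j$. The largest weight occurring in $\mathbf u$ is
$$
\sum_{j=1}^lw_j\bigl(\dim U_{L_j}-\dim U_{L_{j+1}}\bigr)
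=w_1c'l+\sum_{j=2}^l(w_j-w_{j-1})\dim U_{L_j}
>c'\sum_{j=1}^lw_j=0 .
$$
By the Hilbert--Mumford criterion \cite[Theorem 2.1]{GIT}, a vector that has a positive weight for every nontrivial one-parameter subgroup has a closed orbit. So, for any starting inner product on $L$, the norm attains a minimum on $SL(L)\cdot\mathbf u$. After translating the inner product, we may assume that the minimum is attained at $\mathbf u$.

Differentiating the norm gives $\Tr((\Id\ot X)\Pi)=0$ for every traceless Hermitian operator $X$ on $L$. Hence $\Tr_B\Pi$ is scalar, and comparing traces gives $\Tr_B\Pi=c'\Id_L$.
\end{proof}

\subsection{Averaging over $\Sigma$}
We use the notation of \S\ref{oddconstr}, with the monomials orthonormal in $B$.

\begin{lemma}\label{expansion}
Let $L$ be a Hermitian space of dimension at most $m$, and let $\psi\neq0$ be a bilinear form on $L$. Let $\Pi$ be the orthogonal projection onto a subspace $U\subset B\ot L$, and suppose $\Tr_B\Pi\geq\delta N_0\Id_L$. Then for some $\sigma\in\Sigma$,
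$$
\rank\bigl((Y_\sigma\ot\psi)|_{U\times U}\bigr)\geq\Bigl(\delta^2-m\bigl(\eta+\tfrac{4k^2}{g}\bigr)\Bigr)N_0 .
$$
\end{lemma}

\begin{proof}
Write bilinear forms as matrices in orthonormal bases, and scale $\psi$ to have operator norm one.

\emph{The blocks of $Y_\sigma$.} Let $\sigma=(\mu,\kappa,\theta)$. Call a $k$-set $J$ \emph{free} if it contains no pair of $\mu$. For free $J$, the matrix $Y_\sigma$ maps $B_J$ isometrically onto $B_{\mu J}$, where $\mu J$ is the set of partners of the elements of $J$. Index the bases of both spaces by $\BF_2^{\nu k}$, using the $k$ pairs that $J$ meets. Up to sign, this block is the Pauli matrix
$$
W_{t,u}:e_z\mapsto(-1)^{u\cdot z}e_{z+t},
$$
where $(t,u)$ consists of the coordinates of $\theta$ attached to those pairs. The block depends on $\kappa$ through the product of the signs $(-1)^{\kappa_j}$ attached to the same pairs.

Let $S_\sigma$ be the sum of these blocks over the free sets $J$. It has operator norm at most one. The proportion of sets that are not free is at most $\binom k2/(g-1)\leq k^2/g$, so $(Y_\sigma-S_\sigma)\ot\psi$ has rank at most $mN_0k^2/g$.

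Put $A=S_\sigma\ot\psi$. Its rank on $U\times U$ is the rank of $\overline\Pi A\Pi$, and this is at least $\|\overline\Pi A\Pi\|^2$ because all singular values are at most one. Since $\dim U\leq mN_0$, it suffices to prove
\begin{equation}\label{avg}
\mathbb E_\sigma\|\overline\Pi A\Pi\|^2\geq\delta^2N_0-\Bigl(\eta+\frac{3k^2}{g}\Bigr)\dim U .
\end{equation}
Write $\Pi_{J,J'}$ for the blocks of $\Pi$, and $A_J:B_J\ot L\to B_{\mu J}\ot L$ for those of $A$. Then $\sum_{J,J'}\|\Pi_{J,J'}\|^2=\dim U$, and
\begin{equation}\label{expand}
\|\overline\Pi A\Pi\|^2=\sum_{J,J'\text{ free}}\Tr\bigl(\overline\Pi_{\mu J',\mu J}\,A_J\,\Pi_{J,J'}\,A_{J'}^*\bigr).
\end{equation}

\emph{Terms with $J\neq J'$.} Averaging over $\kappa$ kills such a term unless $J$ and $J'$ meet the same pairs of $\mu$. This relation is preserved by $(J,J')\mapsto(\mu J',\mu J)$. By Cauchy--Schwarz, the surviving terms have total absolute value at most $\sum\|\Pi_{J,J'}\|^2$, where the sum is over related $J\neq J'$.

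For fixed $J\neq J'$ to be related, a given element of $J'\setminus J$ must be matched into $J$. This has probability $k/(g-1)\leq2k^2/g$. So these terms contribute at least $-(2k^2/g)\dim U$ to the average.

\emph{Terms with $J=J'$.} We use the argument of \cite{AS}. The Pauli matrices form an orthogonal basis of the $D\times D$ matrices. Conjugation by $W_{t,u}$ multiplies each of them by a character of $(t,u)$, which is trivial only for the identity matrix. Put $\rho_J=\Tr_{B_J}\Pi_{J,J}$. Since $\Theta$ is $\eta$-biased,
$$
\Bigl\|\mathbb E_\theta\bigl(A_J\Pi_{J,J}A_J^*\bigr)-\frac{\Id}{D}\ot\psi\rho_J\psi^*\Bigr\|\leq\eta\,\|\Pi_{J,J}\| .
$$
By Cauchy--Schwarz again, the diagonal terms of \eqref{expand} contribute at least
$$
\mathbb E_\mu\sum_{J\text{ free}}\gamma(J,\mu J)-\eta\dim U,\qquad\text{where }\ 
\gamma(J,J'):=\frac1D\Tr\bigl(\overline\rho_{J'}\,\psi\rho_J\psi^*\bigr).
$$
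As $0\leq\rho_{J'}\leq D\Id_L$, we have $0\leq\gamma(J,J')\leq\Tr\rho_J$.

If $J$ and $J'$ are disjoint, then $\mu J=J'$ forces $J$ to be free, and this event has probability
$$
\frac{k!}{(g-1)(g-3)\cdots(g-2k+1)}\geq\binom gk^{-1}.
$$
For fixed $J$, the proportion of sets $J'$ that meet $J$ is at most $k^2/g$. With $\rho=\sum_J\rho_J=\Tr_B\Pi$, we obtain
\begin{align*}
\mathbb E_\mu\sum_{J\text{ free}}\gamma(J,\mu J)
&\geq\binom gk^{-1}\sum_{J,J'}\gamma(J,J')-\frac{k^2}{g}\dim U\\
&=\frac{\Tr(\overline\rho\,\psi\rho\psi^*)}{N_0}-\frac{k^2}{g}\dim U .
\end{align*}
Finally, $\rho\geq\delta N_0\Id_L$ and $\|\psi\|\geq1$, so the last trace is at least $\delta^2N_0^2$. Adding the two contributions proves \eqref{avg}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AH} J. Alexander and A. Hirschowitz, \emph{Polynomial interpolation in several variables}, J. Algebraic Geom. \textbf{4} (1995), 201--222.

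\bibitem{AFT} B. Alexeev, M. A. Forbes, and J. Tsimerman, \emph{Tensor rank: some lower and upper bounds}, 26th IEEE Conference on Computational Complexity, 2011, 283--291.

\bibitem{AGHP} N. Alon, O. Goldreich, J. H{\aa}stad, and R. Peralta, \emph{Simple constructions of almost $k$-wise independent random variables}, Random Structures Algorithms \textbf{3} (1992), 289--304.

\bibitem{AS} A. Ambainis and A. Smith, \emph{Small pseudo-random families of matrices: derandomizing approximate quantum encryption}, RANDOM 2004, Lecture Notes in Comput. Sci. 3122, 249--260.

\bibitem{BR} A. Bernardi and K. Ranestad, \emph{On the cactus rank of cubic forms}, J. Symbolic Comput. \textbf{50} (2013), 291--297.

\bibitem{BB} W. Buczy\'nska and J. Buczy\'nski, \emph{Secant varieties to high degree Veronese reembeddings, catalecticant matrices and smoothable Gorenstein schemes}, J. Algebraic Geom. \textbf{23} (2014), 63--90.

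\bibitem{DM} M. Dole\v{z}\'alek and M. Micha{\l}ek, \emph{Nonlinear methods for tensors: determinantal equations for secant varieties beyond cactus}, preprint, 2026.

\bibitem{Dvir} Z. Dvir, \emph{Tensor rank and dimension expanders}, arXiv:2511.02670.

\bibitem{EGOW} K. Efremenko, A. Garg, R. Oliveira, and A. Wigderson, \emph{Barriers for rank methods in arithmetic complexity}, ITCS 2018; arXiv:1710.09502.

\bibitem{Gal} M. Ga{\l}\c{a}zka, \emph{Vector bundles give equations of cactus varieties}, Linear Algebra Appl. \textbf{521} (2017), 254--262.

\bibitem{GMR} M. Ga{\l}\c{a}zka, T. Ma\'ndziuk, and F. Rupniewski, \emph{Distinguishing secant from cactus varieties}, Found. Comput. Math. \textbf{23} (2023), 1167--1214.

\bibitem{GMOW} A. Garg, V. Makam, R. Oliveira, and A. Wigderson, \emph{More barriers for rank methods, via a ``numeric to symbolic'' transfer}, FOCS 2019.

\bibitem{KN} G. Kempf and L. Ness, \emph{The length of vectors in representation spaces}, Algebraic geometry (Copenhagen, 1978), Lecture Notes in Math. 732, Springer, 1979, 233--243.

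\bibitem{Lan} J. M. Landsberg, \emph{Nontriviality of equations and explicit tensors in $\BC^m\ot\BC^m\ot\BC^m$ of border rank at least $2m-2$}, J. Pure Appl. Algebra \textbf{219} (2015), 3677--3684.

\bibitem{LM17} J. M. Landsberg and M. Micha{\l}ek, \emph{On the geometry of border rank decompositions for matrix multiplication and other tensors with symmetry}, SIAM J. Appl. Algebra Geom. \textbf{1} (2017), 2--19.

\bibitem{LM} J. M. Landsberg and M. Micha{\l}ek, \emph{Towards finding hay in a haystack: explicit tensors of border rank greater than $2.02m$ in $\BC^m\ot\BC^m\ot\BC^m$}, Theory Comput. \textbf{21} (2025), no.~13, 1--17; arXiv:1912.11927.

\bibitem{LO} J. M. Landsberg and G. Ottaviani, \emph{Equations for secant varieties of Veronese and other varieties}, Ann. Mat. Pura Appl. (4) \textbf{192} (2013), 569--606.

\bibitem{LT} J. M. Landsberg and Z. Teitler, \emph{On the ranks and border ranks of symmetric tensors}, Found. Comput. Math. \textbf{10} (2010), 339--366.

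\bibitem{Lov} B. Lovitz, \emph{Explicit tensors beyond the linear flattening barrier}, arXiv:2610.08504.

\bibitem{LZ} A. Lubotzky and E. Zelmanov, \emph{Dimension expanders}, J. Algebra \textbf{319} (2008), 730--738.

\bibitem{GIT} D. Mumford, J. Fogarty, and F. Kirwan, \emph{Geometric invariant theory}, 3rd ed., Springer, 1994.

\bibitem{Zui} J. Zuiddam, \emph{A note on the gap between rank and border rank}, Linear Algebra Appl. \textbf{525} (2017), 33--44.

\end{thebibliography}

\end{document}
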